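\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem*{introthm*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\reg}{reg}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\degto}{\rightsquigarrow}

\begin{document}

\title{The initial degree and the regularity of all symbolic powers of general points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nagata's question, Iarrobino's conjecture, fat points, symbolic powers, regularity, containment problem}
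\subjclass[2020]{14C20, 14N20, 13F20, 13D40}

\begin{abstract}
Iarrobino conjectured that a large number $s$ of general points of multiplicity $m$ in $\PP^N$ impose the expected number of conditions in every degree. The recent proofs of Nagata's conjecture and its higher-dimensional analogue leave about $(N-1)s^{1/N}$ degrees undecided. We reduce this to a number depending only on $N$, for all $m$ at once, and prove the corresponding theorem on every smooth polarized variety. In particular, the initial degree of every symbolic power is determined up to a constant independent of $s$ and $m$. For $N\geqslant3$, we show that the regularity of every symbolic power either has the expected value or exceeds it by one.
\end{abstract}
\maketitle

\section{Introduction}

Nagata asked for the least degree of a hypersurface having multiplicity at least $m$ at each of $s$ general points of $\PP^N_\CC$. If $I$ is the ideal of the points, this is the initial degree $\alpha(I^{(m)})$. Each point imposes
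$$\mu=\binom{m+N-1}{N}$$
linear conditions, and the expected answer comes from supposing them to be as independent as possible. There are many exceptions when $s$ is small. Iarrobino predicted that there are none when $s$ is large. We state his conjecture without his explicit range for $s$.

\begin{conjecture}[Iarrobino \cite{Ia}]\label{conj}
There is a number $s_0(N)$ such that, for all $s\geqslant s_0(N)$ and all $m,d$, the ideal of $s$ general points in $\PP^N$ satisfies
$$\dim [I^{(m)}]_d=\max\Big\{0,\binom{d+N}{N}-s\mu\Big\}.$$
\end{conjecture}

The conjecture says that $\alpha(I^{(m)})$ and $\reg(I^{(m)})$ both lie within $O_N(1)$ of
$$\delta=\big(s\,m(m+1)\cdots(m+N-1)\big)^{1/N}.$$
For large $m$, this number is close to $s^{1/N}(m+\frac{N-1}2)$.

Most lower bounds for $\alpha(I^{(m)})$ pass through the Waldschmidt constant $\lim\alpha(I^{(m)})/m$. Bisui and Nguy\~{\^e}n \cite{BN} bounded it well enough to prove Chudnovsky's conjecture and the stable Harbourne--Huneke containment for general points. H\`a and Sivakumar \cite{HS} proved Chudnovsky's and Demailly's conjectures for arbitrary points. Evain \cite{Ev1} computed the constant when $s$ is an $N$-th power. Most recently, OpenAI proved Nagata's conjecture \cite{O1} and the maximality of multipoint Seshadri constants for large $s$ in every dimension \cite{O2}. Together with Kawamata--Viehweg vanishing, these last results give, for large $s$,
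$$[I^{(m)}]_d=0\ \text{ if } d<s^{1/N}m,\qquad \text{independent conditions if } d>s^{1/N}(m+N-1)-N-1.$$
The predicted threshold lies in the middle of this gap, whose length grows with $s$. In the other direction, Alexander and Hirschowitz \cite{AH} proved the formula in Conjecture \ref{conj} when $s$ is large in terms of $m$, which covers finitely many symbolic powers of a given ideal. In the plane, the formula is known for all $m$ when $s\geqslant 9$ is a square \cite{CM,Ev2}.

Our first result closes the gap up to a constant, uniformly in $s$ and $m$.

\begin{introthm*}[Theorem \ref{thm:main}]
Let $X$ be a smooth complex projective variety of dimension $N\geqslant2$ and let $L$ be an ample line bundle. There are constants $s_0$ and $C$, depending only on $(X,L)$, with the following property. Let $s\geqslant s_0$ and $m\geqslant1$, and put $\delta=\big(s\,m(m+1)\cdots(m+N-1)/L^N\big)^{1/N}$. For general points $P_1,\dots,P_s$, the map
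$$H^0(X,L^d)\longrightarrow\bigoplus_{i=1}^s L^d\otimes\mathcal O_X/\mm_{P_i}^m$$
is injective for $d\leqslant\delta-C$ and surjective for $d\geqslant\delta+C$.
\end{introthm*}

In $\PP^N$ this answers Nagata's question up to an additive constant depending only on $N$:
$$\delta-C<\alpha(I^{(m)})<\delta\qquad\text{for all } s\geqslant s_0 \text{ and all } m\geqslant 1.$$
Dividing by $m$ recovers the value $s^{1/N}$ of the Waldschmidt constant of very general points. For the regularity we can say much more.

\begin{introthm*}[Theorem \ref{thm:reg}]
Let $N\geqslant3$, $s\geqslant s_0(N)$ and $m\geqslant 1$, and let $d_0$ be the least degree with $\binom{d_0+N}{N}\geqslant s\mu$. Then $s$ general points of multiplicity $m$ in $\PP^N$ impose independent conditions in every degree $d\geqslant d_0+1$. Equivalently, $\reg(I^{(m)})$ is $d_0+1$ or $d_0+2$.
\end{introthm*}

Independence is impossible below $d_0$, so this proves the independence half of Conjecture \ref{conj} in every degree but one. We do not prove the full conjecture: boundedly many degrees remain undecided. As an application, for a binomial number of very general points, we decide the containment $I^{(m)}\subseteq\mm^jI^r$ for all but at most one $m$, for each $r$ and $j$ (Corollary \ref{cor:cont}).

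The proofs degenerate the linear system to monomials whose exponents fill a simplex. We change the side lengths of this simplex by real factors, and then divide it into pieces that each match one fat point exactly. The use of degenerations depending on a real parameter to reach irrational ratios should be credited to the recent work on Nagata's conjecture \cite{O1,O2} (see also \cite{Te}), although we use no result from those papers. Cutting sets of exponents is Dumnicki's method \cite{Du}. Changing two sides at a time is analogous to the treatment of symplectic ellipsoids by Buse and Hind \cite{BuH}. What we add is control of the lattice points: a real shear that loses no monomial (Lemma \ref{lem:shear}), a second-order estimate for its effect (Theorem \ref{thm:reshape}), and an exact tiling that stays within bounded distance of a large simplex (Lemma \ref{lem:tile}).

Section \ref{sec:prel} fixes notation and collects the standard degenerations. The reduction process is developed in Section \ref{sec:red}. Section \ref{sec:init} proves the first theorem, and Section \ref{sec:reg} treats regularity and containments.

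\section{Preliminaries}\label{sec:prel}

We work over $\CC$ and fix $N\geqslant 2$ and $m\geqslant1$. We take $0\in\NN$ and write $v_+=\max\{v,0\}$. The letter $C$ denotes a constant which may change from line to line and never depends on $s$, $m$ or $d$.

\begin{definition}
Let $V$ be a finite-dimensional space of holomorphic functions on a connected manifold of dimension $N$. Let $\rho_s(V)$ be the largest rank of the map $V\to\bigoplus_{i=1}^s\mathcal O_{P_i}/\mm_{P_i}^m$ over all choices of distinct points. We call $V$ \emph{$s$-independent} if $\rho_s(V)=s\mu$, and \emph{$s$-empty} if $\rho_s(V)=\dim V$.

We apply these terms to a finite set $S\subset\ZZ^N$ by taking for $V$ the span of the Laurent monomials with exponents in $S$. We write $S\degto S'$ if $|S|=|S'|$ and $\rho_s(S)\geqslant\rho_s(S')$ for all $s$.
\end{definition}

The largest rank is attained on a dense open set, which is Zariski open in the algebraic case. Hence $\rho_s$ is unchanged by shrinking the manifold, changing coordinates, or multiplying $V$ by a nonzero function. In particular, $\rho_s(S)$ is invariant under affine automorphisms of $\ZZ^N$. If a basis of $V_\epsilon$ converges locally uniformly to a basis of $V_0$, then $\rho_s(V_\epsilon)\geqslant\rho_s(V_0)$ for small $\epsilon$.

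Independence passes to supersets and emptiness passes to subsets. If $S\degto S'$, both properties pass from $S'$ to $S$.

\begin{lemma}[Compression]\label{lem:comp}
Fix a coordinate direction. Form $S'$ by replacing the $c$ points of $S$ on each line in this direction by the points with coordinate $0,\dots,c-1$ on that line. Then $S\degto S'$.
\end{lemma}

\begin{proof}
By Vandermonde's determinant, the span of $c$ distinct powers of $y$ has a basis with vanishing orders $0,\dots,c-1$ at $y=1$. Substitute $y=1+\epsilon\eta$, rescale this basis, and let $\epsilon\to0$.
\end{proof}

\begin{lemma}[Cutting, cf.\ \cite{Du}]\label{lem:cut}
If a hyperplane separates $S$ into $S_1$ and $S_2$, then $\rho_{s_1+s_2}(S)\geqslant\rho_{s_1}(S_1)+\rho_{s_2}(S_2)$.
\end{lemma}

\begin{proof}
A point $P$ of the torus contributes the rows $(b^\beta P^b)_{b\in S}$, $|\beta|<m$, to the interpolation matrix. Let $\phi$ be an affine function that is negative on $S_1$ and positive on $S_2$, with linear part $w$. Move the first $s_1$ points by $\epsilon^w$. Up to scaling rows, this multiplies their entries in column $b$ by $\epsilon^{\phi(b)}$. Now multiply each column $b\in S_1$ by $\epsilon^{-\phi(b)}$. As $\epsilon\to0$, the matrix becomes block diagonal.
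\end{proof}

The next lemma is the usual flag construction of \cite{LM}.

\begin{lemma}\label{lem:flag}
Let $L$ be very ample on a smooth projective variety $X$ of dimension $N$, and let $D=L^N$. For each $d\geqslant0$ there is a set
$$S=\{(i,b)\in\NN\times\NN^{N-1}: |b|\leqslant d,\ i<h_b\},\qquad |h_b-D(d-|b|)|\leqslant C,$$
such that $|S|=h^0(X,L^d)$ and $\rho_s(H^0(X,L^d))\geqslant\rho_s(S)$ for all $s$.
\end{lemma}

\begin{proof}
Choose general sections $\sigma_0,\dots,\sigma_{N-1}$ of $L$. The last $N-1$ cut out a flag of smooth irreducible subvarieties ending in a curve $Y$ of degree $D$. Put $y_j=\sigma_j/\sigma_0$. Successive division and restriction along the flag shows that the lexicographically lowest term in $y$ of a section of $L^d$ is $y^bf_b$, where $f_b\in H^0(Y,L^{d-|b|})$. In particular, $|b|\leqslant d$.

The space $W_b$ of these coefficients contains the image of $H^0(X,L^{d-|b|})$. By Serre vanishing and Riemann--Roch, $h_b=\dim W_b$ is $D(d-|b|)+O(1)$. At a general point of $Y$, with local coordinate $x$, each $W_b$ has vanishing orders $0,\dots,h_b-1$. Thus $S$ is the set of lowest exponents in the coordinates $(x,y)$. Rescaling the coordinates with suitable positive weights degenerates a basis to these monomials.
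\end{proof}

\begin{lemma}\label{lem:waring}
Put $g=2^N+2$. There is $\varepsilon=\varepsilon(N)>0$ such that every large integer $n$ is a sum $K_1^N+\dots+K_g^N$ with integers $K_l\geqslant\varepsilon n^{1/N}$.
\end{lemma}

\begin{proof}
For $k>2^N$, the Hardy--Littlewood formula \cite[Chapter 2]{Va} shows that the number of representations of a large $n$ as a sum of $k$ positive $N$-th powers lies between two positive multiples of $n^{k/N-1}$. By the case $k=g-1$, at most $C\varepsilon n^{g/N-1}$ representations with $g$ terms have some $K_l<\varepsilon n^{1/N}$. For small $\varepsilon$, this is less than the total.
\end{proof}

\section{Reduction Process for Monomial Systems}\label{sec:red}

We write exponents as $(i,k,b)\in\ZZ\times\ZZ\times\ZZ^{N-2}$ and monomials as $x^iy^kz^b$. A \emph{row} is obtained by fixing $(k,b)$. The following lemma merges rows in pairs and shifts each new row by a real multiple of its length.

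\begin{lemma}[Real shear]\label{lem:shear}
Let $S=\{(i,k,b)\in\NN^N: i<R_k(b)\}$ be finite. Suppose that $R_k(b)\geqslant R_{k+1}(b)+2$ whenever $R_{k+1}(b)>0$. For $0<\theta<1$, put
$$\ell_j=R_{2j}+R_{2j+1},\qquad n_j=\min\{R_{2j+1},\lfloor\theta\ell_j/2\rfloor\}.$$
Then $S\degto\{(i,j,b): -n_j(b)\leqslant i<\ell_j(b)-n_j(b)\}$.
\end{lemma}

\begin{proof}
Increasing $\theta$ slightly changes none of the $n_j$, so we may assume that $\theta$ is irrational. For small $q>0$ and $x$ near the unit circle, put
$$w(x)=\sqrt{(1-q^{1-\theta}/x)(1-q^{\theta}x)},\qquad Q=y^2-x^2w^2.$$
Here $x^2w^2$ is a cubic polynomial in $x$. By the hypothesis on the rows, the functions
$$z^bQ^jy^\iota x^i,\qquad \iota\in\{0,1\},\quad 0\leqslant i<R_{2j+\iota}(b),$$
lie in the span of $S$. They form a basis, as one sees from their leading terms in $y$. Use $(x,Q,z)$ as coordinates near the branch $y=xw$, and rescale $Q$ towards zero. The limit is $\bigoplus z^bQ^jW_{j,b}$, where, with $R=R_{2j}(b)$ and $R'=R_{2j+1}(b)$,
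$$W_{j,b}=\langle x^i:0\leqslant i<R\rangle\oplus\langle x^pw:1\leqslant p\leqslant R'\rangle.$$
This sum is direct because $w$ is not a rational function. It remains to find the limit of $W_{j,b}$ as $q\to0$. We may assume that $R'>0$, so that $R'<R$.

Write $\sqrt{1-v}=1-\sum_{l\geqslant1}\kappa_lv^l$. Since
$$\kappa_l=\frac1\pi\int_0^1v^{l-3/2}(1-v)^{1/2}\,dv,$$
every Hankel determinant $\det(\kappa_{l+i+i'})_{0\leqslant i,i'<n}$ with $l\geqslant1$ is positive. Uniformly for $l\geqslant1$, the Laurent coefficients of $w$ satisfy
$$w_l=-\kappa_lq^{\theta l}(1+O(q)),\qquad w_{-l}=-\kappa_lq^{(1-\theta)l}(1+O(q)).$$
Modulo $1,x,\dots,x^{R-1}$, the space $W_{j,b}$ is described by the matrix $(w_{i-p})$, with rows $i\in\ZZ\setminus[0,R)$ and columns $1\leqslant p\leqslant R'$.

Consider a maximal minor with $n$ negative row indices, and take its Laplace expansion along those rows. If they are matched with the set $A$ of columns, the resulting term carries the power of $q$ with exponent
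$$(1-\theta)\Big(\sum_{p\in A}p-\sum_{i<0}i\Big)+\theta\Big(\sum_{i\geqslant R}i-\sum_{p\notin A}p\Big).$$
For fixed $n$, this is least exactly when $A=\{1,\dots,n\}$ and the row set is
$$J_n=\{-n,\dots,-1\}\cup\{R,\dots,R+R'-n-1\}.$$
The least value is $F(n)=(1-\theta)n(n+1)+\theta(R'-n)(R-n-1)$. Its coefficient is, up to sign, a product of two Hankel determinants, so it is nonzero. Since
$$F(n)-F(n-1)=2n-\theta(R+R'),$$
the unique minimum of $F$ on $\{0,\dots,R'\}$ is at $n=n_j(b)$. Thus the ratio of any other maximal minor to the minor with rows $J_n$ tends to zero.

By Cramer's rule, $W_{j,b}$ has a basis consisting of $1,\dots,x^{R-1}$ and of series
$$x^i+\sum_{i'\notin J_n\cup[0,R)}\gamma_{ii'}x^{i'},\qquad i\in J_n,$$
in which every $\gamma_{ii'}$ tends to zero. The estimates on $w_l$ also give $|\gamma_{ii'}|\leqslant Aq^{a|i'|-A}$ for some positive $a,A$ independent of $q$ and $i'$. The series therefore converge to $x^i$ locally uniformly. The limit is spanned by the $x^i$ with $-n\leqslant i<R+R'-n$, as required.
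\end{proof}

We shall compress a slice $b=\text{constant}$ first in the $y$-direction and then in the $x$-direction. The new row $k$ then has length $R'_k$ equal to the number of columns of the slice with more than $k$ points. Suppose that the rows of the slice are nonempty intervals $[u_j,v_j)$, $0\leqslant j\leqslant J$, with both endpoints increasing in $j$. Choose any integer $u_{J+1}\geqslant v_J$. A column $i\in[u_l,u_{l+1})$ has more than $k$ points exactly when $l\geqslant k$ and $i<v_{l-k}$. Hence
\begin{equation}\label{eq:rows}
R'_k=\sum_{j=0}^{J-k}\min\big\{u_{j+k+1}-u_{j+k},\ (v_j-u_{j+k})_+\big\}.
\end{equation}

\begin{definition}
For a vector $\ba=(a_1,\dots,a_N)$ of positive real numbers, put
$$\Sigma(\ba)=\Big\{b\in\NN^N:\sum_{j=1}^N\frac{b_j+1/2}{a_j}<1\Big\}.$$
We call the $a_j$ its \emph{sides}. For $\kappa\leqslant0$ we set $\Sigma(\kappa\ba)=\emptyset$.
\end{definition}

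\begin{theorem}\label{thm:reshape}
Let $a_1\geqslant2a_2$, let $\lambda\geqslant3$ be real, and put $\ba'=(\lambda a_1,a_2/\lambda,a_3,\dots,a_N)$. Then $\Sigma(\ba)\degto S'$ for a set $S'$ with
$$\Sigma\big((1-\eta)\ba'\big)\subseteq S'\subseteq\Sigma\big((1+\eta')\ba'\big),\qquad \eta=C\Big(\frac1{a_1}+\frac1{\lambda a_2}\Big),\quad \eta'=\frac{C\lambda}{a_2}.$$
The constant $C$ is absolute.
\end{theorem}

\begin{proof}
Put $t=a_1/a_2\geqslant2$ and $\sigma=2t\lambda$. Write $\sigma=M+2t\theta$ with $M\in\ZZ$ and $0<2t\theta\leqslant1$. Apply Lemma \ref{lem:shear} with this $\theta$, then the shear $(i,j,b)\mapsto(i+Mj,j,b)$, and then the two compressions. Let $S'$ be the result. All implied constants below are absolute.

Fix a slice and put $u=a_1\big(1-\sum_{j\geqslant3}(b_j+\frac12)/a_j\big)$. Its rows have lengths
$$R_k=\big\lceil u-t(k+\tfrac12)-\tfrac12\big\rceil_+,$$
so Lemma \ref{lem:shear} does apply. Since $\ell_j\leqslant2R_{2j+1}+t+1$ and $\theta\leqslant1/(2t)$, we have $n_j=\lfloor\theta\ell_j/2\rfloor$. Let $J$ be the last index with $\ell_J>0$; if the slice is empty, then $u\leqslant (t+1)/2$ and the bounds below are immediate. Put $L_j=2u-4t(j+\frac12)$. Then
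$$\ell_j=L_j+O(1)\ \ (j<J),\qquad \ell_J=L_J+O(t),\qquad L_j<0\ \ (j>J).$$
After the shear, row $j$ is $[u_j,v_j)$, where
$$u_j=Mj-\lfloor\theta\ell_j/2\rfloor=\sigma j+\tau+O(1),\qquad v_j=u_j+\ell_j,$$
and $\tau$ depends only on the slice. Both endpoints increase, because
$$u_{j+1}-u_j\geqslant M\geqslant6t-1>4t+2\geqslant\ell_j-\ell_{j+1}.$$
Also $\ell_J\leqslant\sigma$, so we may take $u_{J+1}=u_J+\lceil\sigma\rceil$ in \eqref{eq:rows}.

Let $\chi(v)=\min\{\sigma,v_+\}$. We compare \eqref{eq:rows} with $\sum_{j\geqslant0}\chi(L_j-\sigma k)$.
\begin{itemize}
\item Terms with $j>J-k$ vanish in the latter sum, since $L_j-\sigma k\leqslant L_{j+k}<0$.
\item The term $j=J$ occurs only for $k=0$, and its error is $O(t)$.
\item The remaining indices with $L_j-\sigma k\geqslant\sigma+C$ form an initial segment. Their terms in \eqref{eq:rows} are $u_{j+k+1}-u_{j+k}$. These telescope, so their total error is $O(1)$.
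\item The remaining indices with $L_j-\sigma k\leqslant-C$ contribute zero to both sums.
\item This leaves $O(\sigma/t)=O(\lambda)$ indices, each with error $O(1)$.
\end{itemize}
The function $\chi$ is piecewise linear with slopes $0,1$ and two corners. The midpoint rule with step $4t$ therefore gives
$$R'_k=\frac1{4t}\int_{-\infty}^{2u-\sigma k}\chi(v)\,dv+O(t+\lambda).$$
We have $\sigma(v-\sigma/2)\leqslant\int_{-\infty}^v\chi\leqslant\sigma v_+$. The lower bound yields
$$R'_k\geqslant\lambda u-\lambda^2t(k+\tfrac12)-C(t+\lambda).$$
If $R_k'>0$, then $\sigma k\leqslant2u+O(1)$ by \eqref{eq:rows}, and the upper bound yields
$$R'_k\leqslant\lambda u-\lambda^2t(k+\tfrac12)+C\lambda^2t.$$
The corresponding row of $\Sigma(\kappa\ba')$ consists of the $i\geqslant0$ with
$$i+\tfrac12<\lambda u-\lambda^2t(k+\tfrac12)+(\kappa-1)\lambda a_1.$$
Both inclusions follow.
\end{proof}

By permuting coordinates, we can apply Theorem \ref{thm:reshape} to the first side and any other side.

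\section{Exact Tilings and Bounds for the Initial Degree}\label{sec:init}

\begin{definition}
An \emph{$m$-simplex} in $\ZZ^\nu$ is a set $T=\{b:t_0(b),\dots,t_\nu(b)\geqslant1\}$, where the $t_i$ are integral affine functions, $\sum t_i=m+\nu$, and $t_1,\dots,t_\nu$ are affine coordinates on $\ZZ^\nu$. We write $\widehat T$ for the real simplex $\{t_0,\dots,t_\nu\geqslant0\}$. A finite set is \emph{tiled} by $s$ simplices if successive hyperplane cuts divide it into $s$ such sets.
\end{definition}

An $m$-simplex in $\ZZ^N$ is equivalent to the set of monomials of degree less than $m$. It has $\mu$ elements and $\rho_1=\mu$. By Lemma \ref{lem:cut}, a subset of $\ZZ^N$ tiled by $s$ simplices is both $s$-independent and $s$-empty.

\begin{lemma}\label{lem:stack}
Let $T\subset\ZZ^\nu$ be an $m$-simplex and let $\Phi=\sum n_it_i$ with $n_i\in\NN$. Then
$$\{(b,x):b\in T,\ 0\leqslant x<\Phi(b)\}$$
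is tiled by $\sum n_i$ simplices.
\end{lemma}

\begin{proof}
Add up the summands $t_j$ of $\Phi$ in any order, and cut along the graphs of the partial sums, lowered by $1/2$. A layer $H\leqslant x<H+t_j$ is the $m$-simplex defined by the $t_i$ with $i\neq j$ together with
\begin{equation}\label{eq:layer}
t'=x-H+1,\qquad t''=H+t_j-x.
\end{equation}
Indeed, $t'+t''=t_j+1$, so these functions have sum $m+\nu+1$.
\end{proof}

The next lemma is a lattice version of the alcove triangulation of a dilated simplex. Its sides are proportional to $m,m+1,\dots,m+\nu-1$, and this is the source of the product in $\delta$.

\begin{lemma}\label{lem:tile}
For integers $K\geqslant1$ and $\nu\geqslant0$, put
$$\psi_\nu(b)=K-\sum_{j=1}^\nu\frac{b_j}{m+j-1},\qquad\gamma_\nu=\frac{3^\nu-1}2.$$
There is a set $B_\nu\subset\NN^\nu$, tiled by $K^\nu$ simplices, with the following properties.
\begin{enumerate}
\item Each tile $T$ carries a function $\Phi_T=\sum n_it_i$, with $n_i\in\NN$ differing from each other by at most one, such that $|\psi_\nu-\Phi_T/(m+\nu)|\leqslant\gamma_\nu/m$ on $\widehat T$. In particular, $\psi_\nu\geqslant-\gamma_\nu/m$ on $\widehat T$.
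\item $B_\nu$ contains every $b\in\NN^\nu$ with $\psi_\nu(b)>\gamma_\nu/m$.
\item The coefficients of all the $\Phi_T$ add up to $K^{\nu+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_0$ be a point, with $t_0=m$ and $\Phi=Kt_0$. Given $B_\nu$, define
$$B_{\nu+1}=\bigcup_T\{(b,x):b\in T,\ 0\leqslant x<\Phi_T(b)\}.$$
First cut it along the cuts of $B_\nu$. Then cut each part as in Lemma \ref{lem:stack}, always taking next a summand whose remaining coefficient is largest.

Consider a layer $T'$ given by $H\leqslant x<H+t_j$, and write $\Phi_T-H=\sum n_i't_i$. With $n=n'_j\geqslant1$, all the $n_i'$ lie in $\{n-1,n\}$. In the notation of \eqref{eq:layer}, put
$$\Phi_{T'}=\sum_{i\neq j}n_i't_i+(n-1)t'+nt''=\Phi_T-x+n-1.$$
On $\widehat T'$ we have $n-1\leqslant\Phi_{T'}/(m+\nu+1)\leqslant n$. Consequently,
$$\Big|\frac{\Phi_T-x}{m+\nu}-\frac{\Phi_{T'}}{m+\nu+1}\Big|\leqslant\frac1{m+\nu}.$$
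Also on $\widehat T'$, we have $t_j\geqslant-1$ and $t_i\geqslant0$ for $i\neq j$, so $\sum|t_i|\leqslant3(m+\nu)$. The affine function $\psi_\nu-\Phi_T/(m+\nu)$ is therefore bounded there by $3\gamma_\nu/m$. Since $\psi_{\nu+1}=\psi_\nu-x/(m+\nu)$ and $\gamma_{\nu+1}=3\gamma_\nu+1$, this proves (1).

Suppose $(b,x)\in\NN^{\nu+1}$ has $\psi_{\nu+1}(b,x)>\gamma_{\nu+1}/m$. By induction, $b$ lies in some tile $T$, and (1) gives $x<\Phi_T(b)$. This proves (2).

The recursion on the coefficients does not involve $m$, so neither does the number of tiles. By (1) and (2), $|B_\nu|/\binom{m+\nu-1}{\nu}\to K^\nu$ as $m\to\infty$. Thus there are $K^\nu$ tiles. Counting the tiles of $B_{\nu+1}$ gives (3).
\end{proof}

\begin{corollary}\label{cor:tile}
For integers $c,K\geqslant1$, put
$$\ba^*(c,K)=\big(cK(m+N-1),\ Km,\ K(m+1),\ \dots,\ K(m+N-2)\big).$$
There is a set $B$, tiled by $cK^N$ simplices, such that
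$$\Sigma\Big(\big(1-\tfrac{C}{Km}\big)\ba^*\Big)\subseteq B\subseteq\Sigma\Big(\big(1+\tfrac{C}{Km}\big)\ba^*\Big),$$
where $C$ depends only on $N$.
\end{corollary}

\begin{proof}
Take the union of the sets $\{(x,b):b\in T,\ 0\leqslant x<c\,\Phi_T(b)\}$ over the tiles $T$ of $B_{N-1}$. The number of tiles follows from Lemma \ref{lem:stack} and Lemma \ref{lem:tile}(3). The inclusions follow from Lemma \ref{lem:tile}(1) and (2).
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:main}
Let $L$ be ample on a smooth projective variety $X$ of dimension $N\geqslant2$. There are constants $s_0,C$, depending only on $(X,L)$, such that the following holds for all $s\geqslant s_0$ and $m\geqslant1$. With $\delta=(N!\,s\mu/L^N)^{1/N}$, the space $H^0(X,L^d)$ is $s$-empty for $d\leqslant\delta-C$ and $s$-independent for $d\geqslant\delta+C$.
\end{theorem}

\begin{proof}
Let $g$ and $\varepsilon$ be as in Lemma \ref{lem:waring}. All large powers of $L$ have nonzero sections, and multiplication by such a section embeds one linear system in another. So we may replace $L$ by a fixed power, at the cost of changing $C$. We thus assume that $L$ is very ample and that $D=L^N\geqslant8\varepsilon^{-N}$. For the same reason, it suffices to consider $\delta/2\leqslant d\leqslant2\delta$. Note that $\delta$ is large if $s_0$ is.

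\emph{Dividing the points.} Put $c=(3N)^ND$. For large $s$, we can write $s=cs'+(c+1)s''$ with integers $s',s''\geqslant s/(4c)$. Applying Lemma \ref{lem:waring} to $s'$ and $s''$, we obtain
$$s=\sum_{l=1}^{2g}s_l,\qquad s_l=c_lK_l^N,\qquad c_l\in\{c,c+1\},\qquad \varepsilon\Big(\frac s{4c}\Big)^{1/N}\leqslant K_l\leqslant\Big(\frac sc\Big)^{1/N}.$$
Put $\theta_l=s_l/s$. Then $\theta_l\geqslant\varepsilon^N/4$, so $\theta_lD\geqslant2$.

\emph{Dividing the monomials.} Let $S$ be the set from Lemma \ref{lem:flag}. Cut it successively by the inequalities
$$i<(\theta_1+\dots+\theta_l)D(d-|b|),\qquad l=1,\dots,2g-1.$$
For $|b|\leqslant d$, the row $b$ of the $l$-th piece has $\theta_lD(d-|b|)+O(1)$ points. After compression in the first direction, this piece becomes a set $S_l$ with
$$\Sigma\big((1-C/d)\ba_l\big)\subseteq S_l\subseteq\Sigma\big((1+C/d)\ba_l\big),\qquad\ba_l=(\theta_lDd,d,\dots,d).$$
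By Lemma \ref{lem:cut}, it suffices to prove that each $S_l$ is $s_l$-empty for $d\leqslant\delta-C$ and $s_l$-independent for $d\geqslant\delta+C$.

\emph{Changing the sides.} Fix $l$ and let $\ba^*=\ba^*(c_l,K_l)$. The product of its entries is $N!\,s_l\mu=\theta_lD\delta^N$. Hence $\ba_l$ and $(d/\delta)\ba^*$ have the same product of entries. For $j\geqslant2$, put $\lambda_j=\delta/a_j^*$. We have
$$m(s/D)^{1/N}\leqslant\delta\leqslant Nm(s/D)^{1/N},\qquad K_lm\leqslant a_j^*\leqslant NK_lm.$$
By the choice of $c$, it follows that $3\leqslant\lambda_j\leqslant C$ and $K_lm\geqslant\delta/C$.

Apply Theorem \ref{thm:reshape} to the first and $j$-th sides, with ratio $\lambda_j$, for $j=2,\dots,N$. Its hypothesis holds at each step, since $\theta_lD\geqslant2$ and the first side only increases. All sides stay comparable to $d$, so each error $\eta,\eta'$ is $O(1/d)$. Passing at each step to the inner simplex, or at each step to the outer one, we find that
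\begin{itemize}
\item $S_l$ is $s_l$-independent if $\Sigma\big(\frac{d-C}{\delta}\,\ba^*\big)$ is;
\item $S_l$ is $s_l$-empty if $\Sigma\big(\frac{d+C}{\delta}\,\ba^*\big)$ is.
\end{itemize}

Finally, let $B$ be the set from Corollary \ref{cor:tile}, which is tiled by $s_l$ simplices. Since $K_lm\geqslant\delta/C$, there is a constant $C'$ such that the first simplex above contains $B$ for $d\geqslant\delta+C'$, and the second is contained in $B$ for $d\leqslant\delta-C'$. As $B$ is both $s_l$-independent and $s_l$-empty, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:alpha}
There are constants $s_0(N)$ and $C(N)$ such that, for all $s\geqslant s_0$ and $m\geqslant1$, the ideal $I$ of $s$ general points in $\PP^N$ satisfies
$$\delta-C<\alpha(I^{(m)})<\delta,\qquad \delta=\big(s\,m(m+1)\cdots(m+N-1)\big)^{1/N}.$$
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{thm:main}. For the upper bound, take $d=\lceil\delta\rceil-1$. Then $\binom{d+N}N>(d+1)^N/N!\geqslant s\mu$.
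\end{proof}

\section{Regularity and Containments for General Points}\label{sec:reg}

In this section $X=\PP^N$ and $\delta=(N!\,s\mu)^{1/N}$. We use the sharper, inner estimate of Theorem \ref{thm:reshape}. Its error is small compared with one degree when the first side is long and the ratio $\lambda$ is large.

\begin{theorem}\label{thm:reg}
Let $N\geqslant3$. There are constants $s_0,C$, depending only on $N$, such that for all $s\geqslant s_0$ and $m\geqslant1$, general points $P_1,\dots,P_s$ of multiplicity $m$ impose independent conditions in every degree
$$d\geqslant\delta-\frac{N+1}2+Cs^{-1/(7N)}.$$
In particular, for $s$ large in terms of $N$ and for every $m$, we have $\reg(I^{(m)})\in\{d_0+1,d_0+2\}$, where $d_0$ is the least degree with $\binom{d_0+N}N\geqslant s\mu$.
\end{theorem}

\begin{proof}
Put
$$\varrho=s^{1/N},\qquad\bar d=d+\frac{N+1}2,\qquad M=\lceil\varrho^{1/7}\rceil,\qquad K=\big\lceil(\varrho^{8/7}/m)^{1/2}\big\rceil.$$
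Then $\varrho m\leqslant\delta\leqslant N\varrho m$ and $K\leqslant2\varrho^{4/7}$. We assume that $\bar d\geqslant\delta$. Let $S=\{b\in\NN^N:|b|\leqslant d\}$.

We first make one side long. The slice $(b_3,\dots,b_N)=b$ of $S$ is a triangle of degree $d'=d-|b|$. Apply the shear $(i,j)\mapsto(i+Mj,j)$ and compress twice. By \eqref{eq:rows}, the new rows have lengths
$$R'_k=\sum_{j\geqslant0}\min\{M,(d'+1-j-Mk)_+\}\geqslant M\big(d'+\tfrac32-M(k+\tfrac12)\big).$$
The inequality is $\sum_{i=1}^v\min\{M,i\}\geqslant Mv-M(M-1)/2$, which holds for every integer $v$. Thus the new set contains $\Sigma(M\bar d,\bar d/M,\bar d,\dots,\bar d)$.

Next, let $a_2,\dots,a_N$ be any positive numbers at most $C_1Km$, where $C_1$ depends only on $N$. We claim that there is a constant $C_2$ with the following property. If
\begin{equation}\label{eq:vol}
e=\bar d-C_2\varrho^{-1/7}\quad\text{and}\quad a_1a_2\cdots a_N=e^N,
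\end{equation}
and $\Sigma(\ba)$ is $s$-independent, then so is $S$.

To see this, apply Theorem \ref{thm:reshape} $N-1$ times to pass from $(M\bar d,\bar d/M,\bar d,\dots,\bar d)$ to $(\bar d/e)\ba$, keeping the inner simplex each time. A side being shortened starts with length at least $\bar d/(2M)$, and its target is at most $CK\bar d/\varrho$. So each ratio satisfies $\lambda\geqslant\varrho/(CKM)$, which is at least $3$ for large $s$. The first side is always at least $M\bar d/2$. Each error is therefore at most
$$C\Big(\frac1{M\bar d}+\frac{KM^2}{\varrho\,\bar d}\Big)\leqslant\frac{C\varrho^{-1/7}}{\bar d}.$$
This proves the claim. We now choose $\ba$ in two ways.

\textbf{Case 1: $m\geqslant\varrho^{8/7}$.} Put $h=m+(N-1)/2$ and take $a_2=\dots=a_N=h$. If $e\geqslant\varrho h$, then $a_1\geqslant sh$, so $\Sigma(\ba)$ contains
$$\Sigma(sh,h,\dots,h)=\{(x,b)\in\NN\times\NN^{N-1}:x<s(m-|b|)\}.$$
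This set is tiled by $s$ simplices, by Lemma \ref{lem:stack}. Pairing the factors of $\delta^N$ gives $\delta\geqslant\varrho\sqrt{m(m+N-1)}\geqslant\varrho h-N^2\varrho/m$. Hence $e\geqslant\varrho h$ as soon as $\bar d\geqslant\delta+C\varrho^{-1/7}$.

\textbf{Case 2: $m<\varrho^{8/7}$.} Now $\varrho^{8/7}\leqslant K^2m\leqslant4\varrho^{8/7}$. Put $C_0=\gamma_{N-1}+N$ and take
$$a_j=(K+C_0/m)(m+j-2),\qquad 2\leqslant j\leqslant N.$$
The row of $\Sigma(\ba)$ over $b=(b_2,\dots,b_N)$ consists of the $x\geqslant0$ with $x+\frac12<R(b)$, where
$$R(b)=a_1\Big(1-\sum_{j=2}^N\frac{b_j+1/2}{a_j}\Big)=\frac{a_1}{K+C_0/m}\Big(\psi_{N-1}(b)+\frac{C_0}m-\sum_{j=2}^N\frac1{2(m+j-2)}\Big).$$
By Lemma \ref{lem:tile}(1), $R\geqslant0$ on $\widehat T$ for every tile $T$ of $B_{N-1}$. Hence $R=\sum r_it_i$ on $T$ with real $r_i\geqslant0$. Apply Lemma \ref{lem:stack} over each $T$ with the coefficients $\lfloor r_i\rfloor$. Since $\sum_{b\in T}t_i(b)=\mu$, we obtain a subset of $\Sigma(\ba)$ tiled by $\tilde s$ simplices, where
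$$\tilde s\geqslant\frac1\mu\sum_{b\in B_{N-1}}R(b)-NK^{N-1}.$$

The number $R(b)$ is the mean of $\widetilde R(y)=a_1(1-\sum y_j/a_j)$ over the unit cube $b+[0,1]^{N-1}$. By \eqref{eq:vol}, the integral of $\widetilde R_+$ over the positive orthant is $e^N/N!$. If $\psi_{N-1}(b)>C_0/m$, then $b\in B_{N-1}$ and $\widetilde R\geqslant0$ on its cube. There are $O((Km)^{N-2})$ other cubes on which $\widetilde R$ takes a positive value, and $\widetilde R=O(a_1/(Km))$ on them. Therefore
$$\tilde s\geqslant s\Big(\frac e\delta\Big)^N\Big(1-\frac C{(Km)^2}\Big)-NK^{N-1}.$$
Since $N\geqslant3$ and $K\leqslant\varrho$, we have
$$\frac\delta{(Km)^2}\leqslant\frac{N\varrho}{K^2m}\leqslant N\varrho^{-1/7},\qquad\frac{\delta K^{N-1}}s\leqslant Nm\Big(\frac K\varrho\Big)^2\leqslant4N\varrho^{-6/7}.$$
It follows that $\tilde s\geqslant s$ when $\bar d\geqslant\delta+C\varrho^{-1/7}$, so $\Sigma(\ba)$ is $s$-independent. This proves the first assertion.

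For the second, the inequality of arithmetic and geometric means gives
$$\Big(d_0+\frac{N+1}2\Big)^N\geqslant N!\binom{d_0+N}N\geqslant\delta^N.$$
So the first assertion applies to $d=d_0+1$ once $Cs^{-1/(7N)}\leqslant1$. The conditions cannot be independent below degree $d_0$, and $\reg(I^{(m)})$ is one more than the least degree in which they are independent.
\end{proof}

\begin{remark}
Theorem \ref{thm:reg} gives the exact value $\reg(I^{(m)})=d_0+1$ unless $\delta-(N+1)/2$ lies within $Cs^{-1/(7N)}$ below an integer. If $s$ is not an $N$-th power, then $\delta=s^{1/N}(m+\frac{N-1}2)+o(1)$ is equidistributed modulo $1$ as $m$ varies. The exact value then holds for all $m$ outside a set of upper density at most $Cs^{-1/(7N)}$.
\end{remark}

We finish with the containment problem. Let $\mm=(x_0,\dots,x_N)$, and write $\delta_m$ to show the dependence of $\delta$ on $m$.

\begin{corollary}\label{cor:cont}
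Let $N\geqslant2$, and let $I$ define $s=\binom{a+N-1}N$ very general points of $\PP^N$, with $a$ large in terms of $N$. Let $m\geqslant r\geqslant1$ and $j\geqslant0$. Then
$$I^{(m)}\subseteq\mm^jI^r\ \text{ if }\ \delta_m\geqslant ra+j+C,\qquad I^{(m)}\not\subseteq\mm^jI^r\ \text{ if }\ \delta_m\leqslant ra+j,$$
where $C$ is the constant of Corollary \ref{cor:alpha}. For each $r$ and $j$, at most one value of $m$ is left undecided.
\end{corollary}

\begin{proof}
Here $\alpha(I)=\reg(I)=a$, so $I^r$ is generated in degree $ra$. Ideals of points satisfy $[I^r]_d=[I^{(r)}]_d$ for $d\geqslant r\reg(I)$; see \cite[\S2.3]{BH}. Thus, for $m\geqslant r$, the containment holds exactly when $\alpha(I^{(m)})\geqslant ra+j$. Now apply Corollary \ref{cor:alpha}. For the last assertion, superadditivity of the geometric mean gives $\delta_{m+1}-\delta_m\geqslant s^{1/N}$, which exceeds $C$ for large $a$.
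\end{proof}

\begin{remark}
For $N\geqslant3$ and large $s$, our results leave Conjecture \ref{conj} open only in the degree $d_0$ and in a bounded number of degrees just below it. We have not computed the constants. The open set of configurations in our statements depends on $m$; they hold for all $m$ simultaneously at very general points.
\end{remark}

\end{document}
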